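# A strictly ergodic C¹ diffeomorphism of the two-torus with positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katok proved that a $C^{1+\alpha}$ surface diffeomorphism with positive topological entropy has a horseshoe. We show that this is false in class $C^1$. We construct two minimal $C^1$ diffeomorphisms of $\mathbb T^2$ with positive entropy, one area-preserving and the other uniquely ergodic. Their derivatives have modulus of continuity $s^{1/\log\log(1/s)}$. This answers, in class $C^1$, Herman's question whether a strictly ergodic diffeomorphism can have positive entropy. It also answers negatively the question of Oliveira and Tian on non-uniform specification for $C^1$ diffeomorphisms.

## 1. Introduction

### Previous results

Katok [Ka] proved that hyperbolic measures of $C^{1+\alpha}$ diffeomorphisms are approximated by periodic orbits. He deduced that a $C^{1+\alpha}$ surface diffeomorphism with positive entropy has a horseshoe. Such a map is therefore neither minimal nor uniquely ergodic.

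Oliveira and Tian [OT] strengthened the approximation to a non-uniform specification property. They asked whether this property holds for every ergodic hyperbolic measure of a $C^1$ diffeomorphism [OT, Question 1.8]. Specification and horseshoes do persist in class $C^1$ when the splitting is dominated [OT, Ge].

Without domination, Pugh [Pu] and Bonatti, Crovisier and Shinohara [BCS] showed that the stable manifold theorem fails in class $C^1$. The measures in [BCS] live on adding machines. They have zero entropy and are limits of periodic measures, so they do not decide whether positive entropy forces periodic orbits.

Herman asked whether, for diffeomorphisms, positive entropy is compatible with minimality or with *strict ergodicity*, meaning minimality together with unique ergodicity [Ka, p. 141]. The best results known to us are the following.

- Herman [He] constructed a minimal analytic example in dimension four.
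- Rees [Re] constructed a minimal *homeomorphism* of $\mathbb T^2$ with positive entropy.
- Béguin, Crovisier and Le Roux [BCL] constructed strictly ergodic homeomorphisms with positive entropy. They asked for the best possible regularity of minimal or strictly ergodic examples on $\mathbb T^2$: "Hölder? $C^1$?" [BCL, §1.2].
- Lin and Tian [LT] recently disproved Katok's intermediate entropy conjecture in dimensions at least three. Their smooth examples have an isolated strictly ergodic Cantor set of positive entropy, but they also have fixed points.

### New results

Put $\omega(s)=s^{1/\log\log(1/s)}$ for $0<s\le e^{-e}$, and extend $\omega$ as a constant for larger $s$. A diffeomorphism is $C^{1,\omega}$ if its derivative has a multiple of $\omega$ as modulus of continuity. The derivative is then Dini continuous, and log-Hölder of every order.

**Theorem A.** *There are $C^{1,\omega}$ diffeomorphisms of $\mathbb T^2$ with positive topological entropy of each of the following kinds:*

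*(a) minimal and area-preserving;*

*(b) minimal and uniquely ergodic.*

*Each is a $C^1$ limit of $C^\infty$ conjugates of one minimal translation, and has that translation as a topological factor.*

By Katok's theorem, $\omega$ cannot be replaced by $s^\alpha$ for any $\alpha>0$.

**Theorem B.** *The sphere has an area-preserving $C^{1,\omega}$ diffeomorphism with positive entropy and exactly two periodic points. The closed disc has one with exactly one periodic point. Every compact surface has one with no hyperbolic periodic point and no horseshoe.*

**Corollary C.** *Each map in Theorem A has an ergodic hyperbolic measure of positive entropy and full support, but no periodic point. Thus Question 1.8 of [OT] has a negative answer. Moreover, at every point $z$,*
$$\limsup_{\rho\to0}\frac{\min\{t>0: f^tB(z,\rho)\cap B(z,\rho)\ne\emptyset\}}{\log(1/\rho)}=\infty .$$
*So the upper bound on return times by Lyapunov exponents ([STV], [OT, Corollary 1.5]) also fails in class $C^1$.*

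The maps in (a) and (b) are different, and we do not claim that area has positive entropy in (a).

### Idea of the proof

As in [AK, Re, BCL], we take a limit of maps $f_n=H_nRH_n^{-1}$, where $R$ is a translation. As in [Re, BCL], the conjugacies are built on towers.

Along a tower of height $q_n$, the map $f_n$ stretches certain thin rectangles by an exponentially large factor $\Lambda$, and then undoes the stretching. A tiny shear inserted at the turning point is amplified by about $\Lambda^2$, much as near a homoclinic tangency [Ne]. So a very small perturbation turns each passage through the tower into one step of a horseshoe. The map $f_{n+1}$ runs this horseshoe forward many times and then backward equally many times. It is therefore still conjugate to $R$.

If the backward run simply retraced the forward run, half of the entropy would be lost at each stage. The key device is to give each tower two types of entrance. An orbit entering by type 0 reveals the even-numbered digits of its abscissa, and an orbit entering by type 1 reveals the odd-numbered digits. The forward run uses type 0 and the backward run uses type 1. The two runs cancel exactly as maps, but they reveal complementary information. The entropy losses are then summable.

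## 2. Preliminaries

We treat three cases together. Cases (a) and (b) give Theorem A, and case (c) gives Theorem B. A parameter $b$ equals $1$ in cases (a) and (c). In case (b) it is an absolute constant in $(0,1/10]$, fixed in §3.1.

The letter $C$ denotes constants independent of $n$ and of the integer $Q_0$ below. We take $Q_0$ large enough for all stated inequalities to hold. The notation $o(1)$ refers to $n\to\infty$.

### 2.1. The translation and its towers

Let $Q_{n+1}=Q_n^{10}$. Put $q_n=Q_n(Q_n+1)$ in cases (a) and (b), and $q_n=Q_n$ in case (c). Define
$$\varepsilon_n=(\log Q_n)^{-1/2},\qquad \theta_n=e^{-\varepsilon_nq_n},\qquad r_n=\frac{1-\varepsilon_n}{2Q_n},$$
$$B_n=[-r_n,r_n]^2,\qquad B_n^\circ=(1-\varepsilon_n)B_n .$$
Then $\sum\varepsilon_n$ is as small as we wish, $q_{n+1}\ge q_n^9$, and $\theta_{n+1}\le e^{-q_n^2}$. Also, $\theta_n$ is smaller than any fixed power of $1/q_n$.

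For large $Q$, every interval of length $\sqrt Q$ contains an integer prime to $Q$. Indeed, if $Q$ has $k$ distinct prime factors, inclusion–exclusion gives at least $2^{-k}\sqrt Q-2^k$ such integers, and $2^k=Q^{o(1)}$.

So we can choose vectors $\alpha_n$ with $|\alpha_{n+1}-\alpha_n|_\infty\le Q_n^{-5}$, as follows. The first coordinate of $\alpha_n$ is a reduced fraction with denominator $Q_n$. The second is a reduced fraction with denominator $Q_n+1$ in cases (a) and (b), and is $0$ in case (c). Thus $\alpha_n$ has order $q_n$ in $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Its multiples form the grid $\frac1{Q_n}\mathbb Z\times\frac1{Q_n+1}\mathbb Z$, or $\frac1{Q_n}\mathbb Z\times\{0\}$ in case (c).

Let $\alpha=\lim\alpha_n$ and $R(z)=z+\alpha$. Then
$$|\alpha-\alpha_n|_\infty\le2Q_n^{-5},\qquad |t\alpha-t\alpha_n|_\infty\le 4Q_n^{-3}\quad(0\le t<q_n).\tag{1}$$

**Lemma 1.**

1. *The squares $R^tB_n$, $0\le t<q_n$, are at mutual distance at least $100r_{n+1}$.*
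2. *For each $n$ there are an integer $p_n$ and times $0=t_0<\dots<t_{2p_n-1}\le q_{n+1}-q_n$ such that*
$$R^{t_j}B_{n+1}\subset B_n^\circ,\qquad t_{j+1}-t_j\ge q_n,\qquad (1-5\varepsilon_n)q_{n+1}\le2p_nq_n\le q_{n+1}.$$
3. *$R$ has no periodic point. In cases (a) and (b) it is minimal, and $q_n\operatorname{area}(B_n)\to1$.*

*Proof.* By (1), the distances in the first assertion are at least
$$(Q_n+1)^{-1}-8Q_n^{-3}-2r_n\ge Q_n^{-2}.$$

We have $R^tB_{n+1}\subset B_n^\circ$ whenever $0\le t<q_{n+1}$ and $t\alpha_{n+1}$ lies in the centred square of half-side $(1-\varepsilon_n)r_n-1/Q_{n+1}$. Put $d=1$ in case (c) and $d=2$ otherwise. The number of such $t$ is at least
$$\big((1-\varepsilon_n)^2Q_{n+1}/Q_n-3\big)^d\ge(1-5\varepsilon_n)q_{n+1}/q_n+2 .$$
These times are $q_n$-separated, by the first assertion. Discarding the last one or two gives the second assertion.

The first assertion shows that $\alpha$ has infinite order. In cases (a) and (b), its multiples are dense by (1). The area statement is immediate. ∎

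We call the squares $R^tB_n$, $0\le t<q_n$, the *levels* of the $n$-th tower. The time interval $[t_j,t_j+q_n)$ is the $j$-th *passage*, and $c_j=t_j\alpha\in B_n$ is its *port*. These are the ports of stage $n$. A passage and its port have *type* $0$ if $j<p_n$, and type $1$ otherwise.

### 2.2. Small maps and moves

Call a smooth diffeomorphism $g$ *$(\gamma,s)$-small* if $\|Dg-I\|_\infty\le\gamma$ and $\|D^2g\|_\infty\le\gamma/s$. The function $\omega$ is nondecreasing, and $\omega(s)/s$ is nonincreasing. Hence such a map satisfies
$$[Dg]_\omega:=\sup_{z\neq z'}\frac{\|Dg(z)-Dg(z')\|}{\omega(|z-z'|)}\le\frac{2\gamma}{\omega(s)}.\tag{2}$$

A *move at scale $\rho$* in a square is the time-one map of a smooth vector field $V$, compactly supported in the interior, with $\|DV\|_\infty\le C$ and $\|D^2V\|_\infty\le C/\rho$. By Gronwall's inequality, for every $L\ge1$ a move is a composition of $L$ equal *pieces*, each $(C/L,\rho)$-small.

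The next lemma lines up many points using few moves.

**Lemma 2.** *Let $B=[-r,r]^2$, $r\le1$, contain disjoint squares $c_i+[-\rho,\rho]^2$. Let $T\ge\max(1,\log(1/\rho))$ and $e^{-T}\le\mu_i\le e^T$. There is a composition of at most $CT$ Hamiltonian moves at scale $\rho$ in $B$ which, for every $i$, has the form*
$$c_i+(x,y)\longmapsto(\mu_ix,\ y_i+y/\mu_i)\qquad\text{for }|x|,|y|\le e^{-CT},$$
*where $|y_i|\le e^{-T}$.*

*Proof.* Call $\{0\}\times[-\frac12,\frac12]$ the *spine* of $[-1,1]^2$. Multiply the Hamiltonian $xy$ by a cutoff that is supported in the open square and equals $1$ near the spine. The resulting flow $P_t$ equals $\operatorname{diag}(e^t,e^{-t})$ near the spine for $t\ge0$, and near the origin for all $t$. We transfer spines and maps to other squares by translation and homothety.

Define a map $\Psi$ of $[-1,1]^2$ as follows. First apply $P_{\log10}$ in each of the four quarters. Their spines become segments of length $1/20$. Slide the two left segments vertically to heights $\pm0.1$, and the two right segments to heights $\pm0.3$. Then slide each horizontally onto the spine of the big square. Each slide is generated by a linear Hamiltonian, cut off away from the other segments.

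Thus $\Psi$ is a fixed finite composition of Hamiltonian moves. It maps the four small spines into the big spine, and near each it is affine with linear part $\operatorname{diag}(10,1/10)$.

Choose $m\le CT$ so that the dyadic subsquares of $B$ of generation $m$ have half-side in $(\rho/8,\rho/4]$. Each $c_i$ lies in such a square $S_i$, and these squares are distinct. Perform the following operations.

1. By a move supported in $c_i+(-\rho,\rho)^2$, translate a neighbourhood of $c_i$ to the centre of $S_i$.
2. In $S_i$ apply $P_{s_i}$, where $s_i=\log\mu_i-m\log10-T$.
3. For $l=m-1,\dots,0$, apply $\Psi$ in every dyadic square of generation $l$.
4. Apply $P_T$ in $B$.

Operations in squares with disjoint interiors are done simultaneously, and flows are cut into time intervals of length at most one. This gives at most $CT$ moves at scale $\rho$.

The linear parts at $c_i$ multiply to $\operatorname{diag}(\mu_i,1/\mu_i)$. After step 3 the image of $c_i$ is on the spine of $B$, so its final position is as stated. Each move is $C$-Lipschitz, and is affine within distance $\rho/C$ of the current image of $c_i$. Hence the composition is affine within distance $e^{-CT}$ of $c_i$. ∎

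## 3. The induction

At stage $n$ we construct the following objects:

- a $C^\infty$ diffeomorphism $H_n$ of $\mathbb T^2$, area-preserving if $b=1$;
- a number $\Lambda_n$ and a finite set of *letters* $\mathcal A_n\subset[0,\frac1{10}]$;
- a set of times $E_n$ with $0\in E_n\subset\{0,\dots,q_n-1\}$, and a time $m_n$ with $e_n:=\max E_n<m_n<q_n$.

For $0\le u\le2$, define the *track*
$$\Gamma_n(u)=\{(x,y):\ |x-\theta_n^5u|\le1/\Lambda_n,\ |y|\le\theta_n\}.$$
By (P1) below, it lies in the interior of $B_{n+1}$. Put $\delta=e^{-q_0}$. We require five properties.

**(P1) Size.** We have $\#\mathcal A_n\le\Lambda_n\le e^{q_n}$ and
$$\log\#\mathcal A_n\ \ge\ \tfrac34q_n\prod_{i<n}(1-9\varepsilon_i)\ \ge\ \tfrac12q_n .$$

**(P2) Free levels.** $H_n$ is the identity on $R^tB_n$ for $t\in E_n$. For $n\ge1$, we have $\#E_n=q_{n-1}$ and $e_n\le6\varepsilon_{n-1}q_n$.

**(P3) Turning point.** Let $n\ge1$, let $c$ be a port of stage $n$, and let $a\in\mathcal A_n$. Then $H_nR^{m_n}$ is affine on $c+\Gamma_n(a)$, and its linear part $A$ satisfies
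$$|A(1,0)|\le\frac{\Lambda_n}{\theta_n},\qquad |A(0,1)|\le\frac1{\theta_n\Lambda_n},\qquad\det A\ge\theta_n .$$

**(P4) Separation.** For distinct $a,\tilde a\in\mathcal A_n$ there are a type $\tau$ and a time $t\in(e_n,q_n)$ such that, for every port $c$ of stage $n$ and type $\tau$,
$$\operatorname{dist}\big(H_nR^t(c+\Gamma_n(a)),\ H_nR^t(c+\Gamma_n(\tilde a))\big)\ge\delta .$$

**(P5) Distortion.** $\operatorname{Lip}(H_n^{\pm1})\le e^{3q_n}$ and $\det DH_n\le q_n^4$.

For $n=0$ take $H_0=\mathrm{id}$, $\Lambda_0=e^{q_0}$, $E_0=\{0\}$ and $m_0=1$. Let $\mathcal A_0$ consist of the multiples of $3\theta_0^{-5}/\Lambda_0$ in $[0,\frac1{10}]$. All the properties hold, with $t=1$ in (P4).

Now suppose stage $n$ has been constructed. In the rest of this section we drop the index $n$ and use a prime for the index $n+1$. Put
$$\lambda=\theta^2\Lambda,\qquad\beta=\lambda^2,\qquad N=p-q^2,\qquad\Lambda'=\beta^{N+1}.$$
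By (P4), distinct letters have disjoint tracks. So they differ by more than $2\theta^{-3}/\lambda\ge100/\lambda$. In particular,
$$e^{q/2}\le\#\mathcal A\le\lambda\le e^q .\tag{3}$$

### 3.1. A horseshoe in $B'$

On $B'$ we use the coordinates
$$(u,\eta)=\theta^{-5}(x,y),\qquad \xi=u+b\eta/\beta .$$
If $b=1$, put $u_*=0$. In case (b), choose any $u_*\in1+\mathcal A$. Let $o$ be the point with $(u,\eta)=(u_*,0)$.

**The shear $v$.** The numbers $w=a+\tilde a/\lambda$, with $(a,\tilde a)\in\mathcal A^2$, are $100/\beta$-separated. For each such $w$, put
$$X=\beta(u-w),\qquad Y=\theta^4\eta .$$
Equivalently,
$$x=\theta^5w+\theta\Lambda^{-2}X,\qquad y=\theta Y.\tag{4}$$
The *cell* of $w$ is $\{|X|,|Y|\le\frac12\}$. The cells are disjoint, and the cell of $a+\tilde a/\lambda$ lies in $\Gamma(a)$.

Define $\varphi_w$ by
$$b\varphi_w=\beta(u-w)-u_*-\frac{b^2}\beta(u_*-u).$$
This is an affine function of $X$. On the cell, both $b\varphi_w$ and its $X$-derivative are bounded by $2$.

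Fix a cutoff $\chi$ supported in $(-\frac12,\frac12)^2$ and equal to $1$ on $[-\frac13,\frac13]^2$. On the cell of $w$, let $v$ be the time-one map of
$$\dot X=-\partial_Y\mathcal H,\qquad \dot Y=\partial_X\mathcal H,\qquad\mathcal H=\theta^4\chi(X,Y)\int_0^X\varphi_w\,dX .$$
Outside the cells, let $v$ be the identity.

The map $v$ preserves area and preserves each cell. In the coordinates $(X,Y)$, the maps $v^{\pm1}$ are $(C\theta^4,1)$-small. In the coordinates $(u,\eta)$, the map $v$ displaces points by at most $C_0/b$, where $C_0\ge1$ depends only on $\chi$. In case (b) we fix
$$b=\frac1{10C_0}.$$

**The spiral $h$.** Fix a smooth $\psi$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. In complex notation, let $h$ be the time-one map of
$$\dot z=\psi(|z-o|/r')^2\,(\log b-i\pi/2)\,(z-o).$$
It is a move at scale $r'$, and its flow preserves area if $b=1$. The disc $D=\{|z-o|\le r'/2\}$ contains all the cells, and on $D$ we have
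$$h(u,\eta)=(u_*+b\eta,\ b(u_*-u)).$$

Put $F=h\circ v$.

**Lemma 3.** *Suppose that $|\beta(\xi-w)|\le\frac18$ and $b|\eta|\le\frac16$. Then the point lies in the cell of $w$, and its image under $F$ has coordinates*
$$\hat\xi=\beta(\xi-w),\qquad\hat\eta=b(u_*-\xi)+\frac{b^2}{\beta}\eta .\tag{5}$$
*Moreover, $b|\hat\eta|\le\frac16$.*

*Proof.* We have $|X|\le\frac18+\frac16<\frac13$ and $|Y|\le C\theta^4$. So the trajectory defining $v$ stays where $\chi=1$, and $v(u,\eta)=(u,\eta+\varphi_w)$. Applying $h$ gives
$$\hat u=b\eta+\beta(u-w)-\frac{b^2}\beta(u_*-u),\qquad\hat\eta=b(u_*-u).$$
This is (5). Finally, $b|\hat\eta|=b^2|u_*-u|$. If $b=1$, this equals $|u|\le\frac16$. Otherwise it is at most $2/100$. ∎

### 3.2. The new letters

Let $a_-=\min\mathcal A$, $a_+=\max\mathcal A$ and $\Delta=a_+-a_-$. Thus $100/\lambda\le\Delta\le\frac1{10}$. Define $J\ge1$ by
$$\lambda^{J-1}<\theta'^{-5}\le\lambda^J .$$
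By (3), $J\le11\varepsilon'q'/q$. Since $\varepsilon'=\varepsilon/\sqrt{10}$, Lemma 1 gives
$$2N-J-2\ge(1-9\varepsilon)q'/q .\tag{6}$$

To each word $(a_{J+1},\dots,a_{2N-1})$ in the letters $\mathcal A$, associate the number
$$a'=\Delta^{-1}\sum_{j=J+1}^{2N-1}(a_j-a_-)\lambda^{J-j}\in[0,\tfrac1{10}].$$
Distinct words give distinct numbers, because the letters are $100/\lambda$-separated. Let $\widetilde{\mathcal A}$ be the set of these numbers.

We allow $\mathcal A'$ to be any subset of $\widetilde{\mathcal A}$ with at least $\#\widetilde{\mathcal A}/q$ elements. In cases (a) and (c) we take $\mathcal A'=\widetilde{\mathcal A}$. The choice in case (b) is made in §6. It does not affect $H'$.

By (6),
$$\log\#\mathcal A'\ge(2N-J-2)\log\#\mathcal A\ge(1-9\varepsilon)\frac{q'}q\log\#\mathcal A .$$
By (3), $\#\mathcal A'\le\lambda^{2N+2}=\Lambda'\le e^{2pq}\le e^{q'}$. This proves (P1) at stage $n+1$.

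For $u'\in\{a',1+a'\}$, extend the word of $a'$ to a sequence $(a_j)_{j\ge0}$. All new entries are $a_-$, except that $a_J=a_+$ when $u'=1+a'$. For $\tau\in\{0,1\}$ put
$$s=\frac{a_-}{1-1/\lambda},\qquad\kappa_\tau=\Delta\lambda^{\tau-J}\theta'^{-5}\in[\lambda^{-2},\lambda].$$
These definitions give
$$s+\kappa_\tau\theta'^5u'=\sum_{l\ge0}a_{\tau+l}\lambda^{-l}.\tag{7}$$

### 3.3. Feeding the new tracks into the horseshoe

We define a diffeomorphism $\Phi$ of $B'$ in three steps.

1. In case (b), apply a map equal to $z\mapsto bz$ on $B'^\circ$. For this, cut off the field $-\varepsilon'z$ between $B'^\circ$ and $\partial B'$, and follow it for time $|\log b|/\varepsilon'$. This takes at most $C/\varepsilon'$ moves at scale $r_{n+2}$. If $b=1$, do nothing.
2. Apply Lemma 2 in $bB'$ to the points $bc$, where $c$ runs over the ports of stage $n+1$. Use $\rho=br_{n+2}$ and $T=3q$. For a port of type $\tau$, use $\mu=\theta^5\kappa_\tau/b$.
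3. Apply a Hamiltonian move supported in $bB'$ that equals $(x,y)\mapsto(x+\theta^5s-by/\beta,\ y)$ on $\frac14bB'$.

Thus $\Phi$ is a composition of at most $Cq$ moves at scale $r_{n+2}$. In case (b), $\Phi(B'^\circ)\subset bB'\subset D$.

Since $\Lambda'\ge\lambda^J\ge\theta'^{-5}$, points of the new tracks satisfy $|x|,|y|\le\theta'\le e^{-q^2}$. So the formula in Lemma 2 applies to them. For a port $c$ of stage $n+1$ and type $\tau$, and for $(x,y)$ in a new track, the point $\Phi(c+(x,y))$ has coordinates
$$\xi=s+\kappa_\tau x,\qquad\eta=\eta_c+\tilde\kappa_\tau y,\qquad\text{where } |\eta_c|\le e^{-2q},\quad0<\tilde\kappa_\tau\le e^{3q}.\tag{8}$$

For any $z\in B'$, write
$$z_i=F^i\Phi(z),$$
and let $(\xi_i,\eta_i)$ be the coordinates of $z_i$.

**Lemma 4.** *Let $c$ be a port of stage $n+1$ and type $\tau$. Let $a'\in\widetilde{\mathcal A}$, $u'\in\{a',1+a'\}$ and $z\in c+\Gamma'(u')$. Let $(a_j)$ be the sequence of $u'$, and put $\xi_i^*=\sum_{l\ge0}a_{2i+\tau+l}\lambda^{-l}$. Then*
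$$|\xi_i-\xi_i^*|\le\beta^{i-N}/\lambda,\qquad b|\eta_i|\le\tfrac16\qquad(0\le i\le N).$$
*For $i<N$, Lemma 3 applies to $z_i$ with $w_i=a_{2i+\tau}+a_{2i+\tau+1}/\lambda$. In particular,*
$$z_i,\ v(z_i)\in\Gamma(a_{2i+\tau}).\tag{9}$$

*Proof.* The bounds for $i=0$ follow from (7), (8) and $\kappa_\tau/\Lambda'\le\beta^{-N}/\lambda$.

We have $\xi_i^*\in[0,\frac19]$ and $\xi^*_{i+1}=\beta(\xi_i^*-w_i)$. If the bounds hold for some $i<N$, then
$$|\beta(\xi_i-w_i)|\le\tfrac19+\tfrac1\lambda\le\tfrac18 .$$
Lemma 3 now gives (9) and the bounds for $i+1$. ∎

### 3.4. The new conjugacy

For $0\le j<p$, define maps $h_j$ and $v_j$ of $B'$ as follows.

- For $j<q$, put $h_j=\mathrm{id}$.
- Let $h_q,\dots,h_{q^2}$ be the successive moves composing $\Phi$, padded with identities.
- For $q^2<j<p$, put $h_j=h$.
- For $j<q^2$, put $v_j=\mathrm{id}$. For $q^2\le j<p$, put $v_j=v$.

Complete the list by
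$$h_p=\mathrm{id},\qquad h_{2p-j}=h_j^{-1}\quad(0<j<p),\qquad v_{2p-1-j}=v_j^{-1}\quad(0\le j<p).$$

We now schedule these maps as *kicks*. Cut $h_j$ into $\#E$ equal pieces and schedule them at the times $t_j+t$, $t\in E$. Schedule $v_j$ at time $t_j+m$. For $0\le t<q'$, let $k_t$ be the composition, in chronological order, of all kicks scheduled at times less than $t$.

The kicks in the second half undo those in the first half in reverse order. Hence $k_0=k_{q'-1}=\mathrm{id}$. Define
$$K(R^tz)=R^tk_t(z)\qquad(z\in B',\ 0\le t<q'),$$
and let $K$ be the identity elsewhere. This is a smooth diffeomorphism preserving each level of the new tower. It preserves area if $b=1$. Put
$$H'=H\circ K,\qquad E'=\{t_0,\dots,t_{q-1}\},\qquad m'=t_p .$$

For $0\le i<N$, call $j=q^2+i$ and $j=2p-1-q^2-i$ the *two passages of step $i$*. They have types $0$ and $1$ respectively. For either of them, the construction gives
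$$H'R^{t_j+t}(z)=HR^t(c_j+\zeta)\qquad(z\in B',\ e<t<q),\tag{10}$$
where $\zeta=z_i$ or $\zeta=v(z_i)$. Which alternative holds depends only on $j$ and $t$. Here and below, $e$ in a range of times means $e_n$.

### 3.5. Verification of (P2)–(P5)

**(P2).** For $j<q$ we have $k_{t_j}=\mathrm{id}$. Also $R^{t_j}B'\subset B$, where $H$ is the identity. Finally,
$$t_{q-1}\le q'-(2p-q)q\le6\varepsilon q'.$$

**(P3).** Since $R^{t_p}B'\subset B$, on $B'$ we have
$$H'R^{m'}=R^{t_p}\circ h^{-1}F^N\Phi .$$
By Lemma 4, this is affine on each $c+\Gamma'(a')$.

By (5), in the coordinates $(\xi,\eta)$ the linear part of $F^N$ has norm at most $C\beta^N$, and it multiplies the $\eta$-direction by $(b^2/\beta)^N$. Together with (8), this gives
$$|A(1,0)|\le C\theta^5\lambda\beta^N\le\Lambda',$$
$$|A(0,1)|\le C\theta^5e^{3q}\beta^{-N}\le\frac{e^{5q}}{\Lambda'}\le\frac1{\theta'\Lambda'}.$$
Also $\det A=b^{2N}\ge e^{-Cq'/q}\ge\theta'$.

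**(P4).** The words of two distinct new letters differ at some index $2i+\tau$, with $i<N$ and $\tau\in\{0,1\}$. Apply (P4) at stage $n$ to the two old letters at that index. This gives a type $\sigma$ and a time $t$.

One of the two passages of step $i$ has type $\sigma$; call it $j$. By (9) and (10), the type $\tau$ and the time $t_j+t$ separate the two new letters by at least $\delta$. Since $j\ge q^2$, this time exceeds $\max E'$.

**(P5).** Each $k_t$ equals some $k_{t^*}$ with $t^*\le t_p$. So it is a composition of at most $p$ moves, the last possibly partial, and at most $p$ copies of $v$. By (4), $\operatorname{Lip}(v^{\pm1})\le2\Lambda^2$. Thus
$$\operatorname{Lip}(K^{\pm1})\le(Ce^{2q})^p\le e^{2q'},$$
which gives the Lipschitz bound.

The Jacobian bound needs proof only in case (b). Any initial part of $\Phi$ has Jacobian at most $e^{C/\varepsilon'}\le q'$.

After $\Phi$, a point follows the spiral flow until it enters $D$. From then on it stays in $D$, where neither $v$ nor the flow increases area. So it is enough to bound the Jacobian of the spiral flow for times $t\le p$.

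Along that flow, $\rho=|z-o|/r'$ satisfies $\dot\rho=-|\log b|\,\rho\,\psi(\rho)^2$. If $\psi(\rho_0)=0$, the Jacobian is $1$. Otherwise it is
$$\Big(\frac{\rho_t}{\rho_0}\Big)^2\Big(\frac{\psi(\rho_t)}{\psi(\rho_0)}\Big)^2 .$$
The time derivative of $1/\psi(\rho_t)$ is $|\log b|\,\rho_t\,\frac{d\psi}{d\rho}(\rho_t)$, which is bounded. Hence $\psi(\rho_t)/\psi(\rho_0)\le1+Ct$.

It follows that $\det DK\le q'(1+Cp)^2\le q'^3$, and so $\det DH'\le q^4q'^3\le q'^4$. This completes the induction.

## 4. The limit map

### 4.1. Regularity

Put $f_n=H_nRH_n^{-1}$. In the notation of §3.4, we have $KRK^{-1}=R\circ G$, where
$$G(R^tz)=R^tk_{t+1}k_t^{-1}(z)\qquad(z\in B_{n+1},\ 0\le t<q_{n+1}-1)$$
and $G$ is the identity elsewhere. This uses $k_0=k_{q_{n+1}-1}=\mathrm{id}$. So $G$ performs each kick on its own level, and
$$f_{n+1}=f_n\circ g_n,\qquad g_n=H_nGH_n^{-1}.$$

Let $n\ge1$. The kicks have disjoint supports, and they are of two kinds.

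*Pieces of the maps $h_j$.* These act inside free levels of the $n$-th tower, where $H_n$ is the identity. By (P2), their contribution to $g_n$ is $(C/q_{n-1},\,r_{n+2})$-small.

*The shears $v^{\pm1}$.* Each cell lies in a track. By (P3) and (4), on the image of a cell, $g_n$ is conjugate to a $(C\theta_n^4,1)$-small map by an affine map with linear part
$$M=A\cdot\operatorname{diag}(\theta_n\Lambda_n^{-2},\ \theta_n).$$
Both columns of $M$ have length at most $1/\Lambda_n$, and $\det M\ge\theta_n^3\Lambda_n^{-2}$. Therefore
$$\|M\|\le2/\Lambda_n,\qquad\|M^{-1}\|=\|M\|/\det M\le2\Lambda_n\theta_n^{-3}\le e^{2q_n}.$$
Conjugation multiplies the bound on $Dv^{\pm1}-I$ by at most $\|M\|\|M^{-1}\|\le4\theta_n^{-3}$. It multiplies the bound on the second derivative by at most $\|M\|\|M^{-1}\|^2$. So this contribution to $g_n$ is $(C\theta_n,\,e^{-2q_n})$-small.

For large $n$ we have
$$\omega(r_{n+2})\ge q_{n-1}^{-1/2},\qquad\omega(e^{-2q_n})=e^{-2q_n/\log(2q_n)}\ge\theta_n^{1/2}.$$
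The first inequality holds because $r_{n+2}\ge q_{n-1}^{-1001}$. By (2),
$$\sum_n\big(\|Dg_n-I\|_\infty+[Dg_n]_\omega\big)<\infty .\tag{11}$$

Hence the maps $f_n$ are uniformly bi-Lipschitz. Each $g_n$ has fixed points, so its uniform distance from the identity is at most $\|Dg_n-I\|_\infty$. Thus $f_n$ converges uniformly to a map $f$. Moreover,
$$[Df_{n+1}]_\omega\le(1+\|Dg_n-I\|_\infty)^2[Df_n]_\omega+\|Df_n\|_\infty[Dg_n]_\omega ,$$
so $[Df_n]_\omega$ is bounded, by (11). By Arzelà–Ascoli, $f_n\to f$ in $C^1$, and $f$ is a $C^{1,\omega}$ diffeomorphism. It preserves area if $b=1$.

### 4.2. Entropy

The map $g_n$ is supported in
$$\Omega_n=\bigcup_{t\in E_n\cup\{m_n\}}H_nR^tB_n .$$
The set $\Omega_{n+1}$ is a union of squares $R^{t_j}B_{n+1}$, so $\Omega_{n+1}\subset B_n\subset\Omega_n$. Therefore $f=f_n$ outside $\Omega_n$. This has the following consequence.

**(O)** For $z\in B_n$, each of the sequences
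$$(H_nR^tz)_{e_n<t\le m_n}\qquad\text{and}\qquad(H_nR^tz)_{m_n<t<q_n}$$
is an orbit segment of $f$.

Fix one port of stage $n$ of each type. For a letter $a\in\mathcal A_n$, apply (O) to the two points $c+(\theta_n^5a,0)$. This associates to $a$ four orbit segments of $f$, each of length at most $q_n$. By (P4), for distinct letters some pair of corresponding segments is at distance at least $\delta$ at some time.

Suppose $\mathbb T^2$ is covered by $\mathcal N$ sets of diameter less than $\delta$ for the metric $\max_{0\le t<q_n}\operatorname{dist}(f^t\cdot,f^t\cdot)$. For each of the four segments, choose a set containing its initial point. This quadruple of sets determines the letter. Hence
$$\mathcal N^4\ge\#\mathcal A_n\ge e^{q_n/2}.$$
Since $\delta$ does not depend on $n$, we obtain
$$h_{\rm top}(f)\ge\tfrac18 .$$

### 4.3. The semiconjugacy

Put $\pi_n=H_n^{-1}$. Then $\pi_{n+1}=K^{-1}\pi_n$, and $K$ displaces points by at most $\operatorname{diam}B_{n+1}$. So $\pi_n$ converges uniformly to a continuous surjection $\pi$, and
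$$\sup\operatorname{dist}(\pi,\pi_n)\le4r_{n+1},\qquad\pi\circ f=R\circ\pi .\tag{12}$$
In particular, $f$ has no periodic point.

## 5. Minimality in cases (a) and (b)

Let $U$ be an open disc. We shall show that $U$ contains an entire fibre of $\pi$. By compactness, it then contains $\pi^{-1}(V)$ for some nonempty open set $V$. Since $R$ is minimal, every orbit of $f$ then meets $U$.

*The set $\pi(U)$ is not a point.* By (P5), $\pi_n(U)$ has area at least $q_n^{-4}\operatorname{area}(U)$. So its diameter is at least $c_Uq_n^{-2}$ for some $c_U>0$. Since $r_{n+1}=O(q_n^{-5})$, the claim follows from (12). Hence $\pi(U)$ contains a path of diameter at least $10r_l$ for some $l\ge1$.

*The set $\pi(U)$ contains a point away from all late towers.* Let $W_n$ be the closed $4r_{n+1}$-neighbourhood of the $n$-th tower. We claim that a path of diameter at least $10r_n$ has a subpath of diameter at least $10r_{n+1}$ that misses $W_n$.

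This is clear if the path misses $W_n$. Otherwise it comes within $4r_{n+1}$ of some level, and it also leaves the $20r_{n+1}$-neighbourhood of that level. Take a subpath along which the distance to that level stays between $5r_{n+1}$ and $20r_{n+1}$ and attains both values. By Lemma 1 it misses $W_n$, which proves the claim.

Taking nested subpaths gives a point $z\in\pi(U)$ that lies outside $W_n$ for all $n\ge l$.

*The fibre over $z$ is a point.* Suppose $\pi(y)=z$ and $n\ge l$. By (12), $\pi_n(y)$ lies outside the $n$-th tower. Hence $\pi_n(y)=\pi_{n-1}(y)$. It follows that $z=\pi_{l-1}(y)$, so $y=H_{l-1}(z)$.

Since $z\in\pi(U)$, this one-point fibre lies in $U$. So $f$ is minimal, and Theorem A(a) is proved. ∎

## 6. Unique ergodicity in case (b)

We first choose the letters so that their tracks have nearly the same statistics, in the spirit of Hahn and Katznelson [HK]. We then use the contraction of $h$ to force all orbits to spend most of their time in such tracks. We return to the notation of §3.

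### 6.1. Choice of the letters

For $a'\in\widetilde{\mathcal A}$ and $\tau\in\{0,1\}$, let $Z(\tau,a')$ be the union of the sets $c+\Gamma'(u')$. Here $c$ runs over the ports of stage $n+1$ and type $\tau$, and $u'\in\{a',1+a'\}$.

**Lemma 5.** *For all but $o(q')$ times $t\in[0,q')$, every set $H'R^tZ(\tau,a')$ has diameter at most $e^{-q}$.*

*Proof.* Take $z,\tilde z\in Z(\tau,a')$. For $i\ge J$ they have the same value of $\xi_i^*$ in Lemma 4. So $|\xi_i-\tilde\xi_i|\le\beta^{i-N}$ for $J\le i\le N$. By (5) and induction,
$$|\eta_i-\tilde\eta_i|\le\beta^{i-N}+\beta^{J-i}/b\qquad(J\le i\le N).$$

Suppose $J+10\le i\le N-10$. Since $v(z_i)=h^{-1}(z_{i+1})$, both $|z_i-\tilde z_i|$ and $|v(z_i)-v(\tilde z_i)|$ are at most $C\beta^{-9}\le Ce^{-9q}$.

By (10) and (P5), the conclusion holds at all times $t_j+t$ with $e_n<t<q$, where $j$ is either passage of such a step $i$. The number of these times is
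$$2(N-J-19)(q-e_n-1)=(1-o(1))q'. \qquad ∎$$

Give the space of probability measures on $\mathbb T^2$ the Kantorovich (Wasserstein-1) metric. For each $a'\in\widetilde{\mathcal A}$, choose points $z^\tau\in Z(\tau,a')$ and form the pair of measures
$$\frac1{q'}\sum_{0\le t<q'}\delta_{H'R^tz^\tau},\qquad\tau=0,1 .$$

The space of pairs of measures is compact. So it can be divided into at most $q_n$ sets of diameter $o(1)$. Choose a set containing the pairs of the largest number of letters, and let $\mathcal A'$ consist of those letters. This choice is allowed by §3.2.

By Lemma 5, for every $n\ge1$ there are then measures $\nu_n^0,\nu_n^1$ with the following property.

**(S)** Let $c$ be a port of stage $n$ and type $\tau$, let $u\in\mathcal A_n\cup(1+\mathcal A_n)$, and let $\zeta_t\in\Gamma_n(u)$ be arbitrary points. Then
$$\frac1{q_n}\sum_{0\le t<q_n}\delta_{H_nR^t(c+\zeta_t)}$$
is within $o(1)$ of $\nu_n^\tau$, uniformly in all these choices.

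### 6.2. Trapping

Call step $i$ *good* for $z$ if $z_i$ and $v(z_i)$ lie in one track $\Gamma(u)$ with $u\in\mathcal A\cup\{u_*\}$.

**Lemma 6.** *For every $z\in B'^\circ$, all but at most $Cq$ of the steps $0\le i<N$ are good.*

*Proof.* We have $z_0=\Phi(z)\in D$ and $F(D)\subset D$. Let $d_i$ be the distance from $z_i$ to $o$ in the coordinates $(u,\eta)$. Then $d_0\le\theta^{-5}\le e^q$, and
$$d_{i+1}\le b(d_i+C_0/b)=bd_i+C_0 .$$
So $d_i\le2C_0$ for all $i\ge Cq$.

Any step at which $z_i$ lies in a cell is good, since $v$ preserves the cell. Suppose instead that $z_i$ lies in no cell, for some $i\ge Cq$. Then $v(z_i)=z_i$, and
$$d_{i+1}\le2C_0b=\tfrac15 .$$
The disc of radius $\frac15$ about $o$, in these coordinates, meets no cell, because $u_*\ge1$. From then on the distance to $o$ is multiplied by $b$ at each step. After at most $Cq$ further steps the point lies in $\Gamma(u_*)$ and stays there. ∎

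### 6.3. Conclusion

Put $B^-=(1-2\varepsilon')B'$, and let $y$ satisfy $\pi(y)\in B^-$. By (12), for $0\le t<q'$ we can write
$$f^t(y)=H'R^tz^{(t)}\qquad\text{with } z^{(t)}\in B'^\circ .$$
By (O), the point $z^{(t)}$ is constant on each of the time intervals $(e_{n+1},m_{n+1}]$ and $(m_{n+1},q')$.

The first interval contains the times in (10) for the passages of type $0$. The second contains those for the passages of type $1$. Apply Lemma 6 to each of the two constant values of $z^{(t)}$.

By (10) and (S), there are at least $N-Cq$ passages of each type $\tau$ during which the empirical measure of the orbit of $y$ is within $o(1)$ of $\nu_n^\tau$. Here we also use $e_n=o(q)$. These passages fill a proportion $1-o(1)$ of $[0,q')$. Hence
$$\frac1{q'}\sum_{0\le t<q'}\delta_{f^t(y)}\quad\text{is within $o(1)$ of}\quad\nu_n:=\tfrac12(\nu_n^0+\nu_n^1),\tag{13}$$
uniformly for $y\in\pi^{-1}(B^-)$.

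Now let $y$ be any point. The times $t$ with $R^t\pi(y)\in B^-$ are $q'$-separated. They have density $\operatorname{area}(B^-)$, because $R$ is uniquely ergodic. So the blocks of length $q'$ starting at these times are disjoint, and their union has density
$$q'\operatorname{area}(B^-)=1-o(1).$$

By (13), every limit of empirical measures of every orbit is within $o(1)$ of $\nu_n$. Letting $n\to\infty$ shows that all these limits coincide. Therefore $f$ is uniquely ergodic. Together with §§4–5, this proves Theorem A(b). ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* In case (c), $R$ is a horizontal irrational translation, and $f=R$ outside $\Omega_0=B_0\cup RB_0$. So $f$ preserves the annulus $|y|\le\frac14$ and is an irrational rotation near its boundary. On this annulus it preserves area, has positive entropy, and has no periodic point.

Identify the annulus with a rotationally symmetric annulus in the disc or the sphere, by a map that respects rotations and multiplies area by a constant. Extend $f$ by the rigid rotation. The only periodic points are the centre of the disc, or the two poles of the sphere.

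On an arbitrary compact surface, place the disc example in a small Darboux chart. Join it to the identity by a smooth twist along concentric circles. All periodic points then lie in the region where the map is a rotation, such a twist, or the identity. None of them is hyperbolic, and their closure carries zero entropy. Hence no iterate has an invariant set conjugate to a full shift on two or more symbols. ∎

*Proof of Corollary C.* The variational principle gives an ergodic measure of positive entropy. It has full support, by minimality. Ruelle's inequality [Ru] holds in class $C^1$: entropy is at most the sum of the positive Lyapunov exponents. Applied to $f$ and $f^{-1}$, it shows that the measure has one positive and one negative exponent. The specification properties of [OT] assert the existence of periodic points, so they fail.

For the return times, take $\rho=e^{-4q_n}$. By (P5) and (12), the set $\pi(B(z,\rho))$ has diameter at most $5/Q_{n+1}$. So any return time $t>0$ of this ball satisfies
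$$\operatorname{dist}(t\alpha,0)\le5/Q_{n+1}.$$

Suppose $t\le Q_n^3$. By (1), this forces $t\alpha_n=0$ in $\mathbb T^2$, and so $t\ge q_n$. The first coordinates of $\alpha_n$ and $\alpha_{n+1}$ are distinct multiples of $1/Q_{n+1}$. Hence the first coordinate of $\alpha-\alpha_n$ has absolute value between $1/(2Q_{n+1})$ and $2Q_n^{-5}$. This gives $\operatorname{dist}(t\alpha,0)\ge q_n/(2Q_{n+1})$, a contradiction.

Thus $t/\log(1/\rho)>Q_n^3/(4q_n)$, which tends to infinity. ∎
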